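# The cohomology of Igusa varieties in each degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the regular principal series part of each cohomology group of each Igusa variety attached to a compact Shimura variety of Hodge type, at any prime where the group is quasi-split. This part is semisimple, and an explicit local rule produces it from the cohomology of the Shimura variety. The same holds for intersection cohomology in the PEL case. Under a strong multiplicity one hypothesis, we also identify the Igusa sheaf at a regular Arthur parameter with a sum of pieces of a Hecke eigensheaf, as Fargues's local-global conjecture predicts. No temperedness or genericity is assumed.

## 1. Introduction

Igusa varieties supply the global factor in Mantovan's product formula, so one wants to know their $\ell$-adic cohomology in terms of automorphic representations. Bertoloni Meli and Shin [BMS] organize this problem into point counting, stabilization and comparison of trace formulas. They carry out the stabilization for groups that are quasi-split at $p$. This route has two limitations. The comparison requires an endoscopic classification. Moreover the outcome is an alternating sum, and weights do not separate its terms because Igusa varieties are not proper.

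Much less is known about the individual groups. Kret and Shin [KS] computed $H^0$, and Boyer [Bo] studied all degrees in the Harris–Taylor case. At parameters that are *generic* at $p$ there is a well-developed theory [CS, Ham, HL, YZ]. Genericity excludes Steinberg representations, as well as every representation with a nontrivial Arthur $\mathrm{SL}_2$. For these, Caraiani, Hamann and Zhang [CHZ] expect a description by generalized Hecke eigensheaves, following Fargues [Fa, §7]. They announce a precise conjecture in joint work with Bertoloni Meli and Koshikawa.

This paper computes every degree, for every Igusa variety, on the regular principal series. Steinberg and non-tempered representations are included. We use neither a trace formula nor an endoscopic classification.

### 1.1. Igusa varieties

Let $(\mathsf G,\mathsf X)$ be a Shimura datum of dimension $d$ with Hodge cocharacter $\mu$. Fix primes $p\ne\ell$ and an irreducible algebraic representation $\xi$ of $\mathsf G$, and put $G=\mathsf G_{\mathbb Q_p}$. We work in either of two cases.

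- **(C)** The datum is of Hodge type, the Shimura variety is compact, and $G$ is quasi-split.
- **(P)** The datum is of PEL type A or C, $G$ is unramified, and the boundary of the minimal compactification has codimension at least two. This includes Siegel varieties of genus at least two.

For $b\in B(G,\mu^{-1})$ there is an Igusa variety of dimension $d_b$, with an action of $\mathsf G(\mathbb A^{\infty,p})\times J_b(\mathbb Q_p)$. In case (C), let $H^i_{\rm Sh}$ and $H^i_b$ be the cohomology at infinite level of the Shimura variety and of the Igusa variety, with coefficients in $\mathcal L_\xi$. The compactly supported groups used in [BMS] are obtained by Poincaré duality. In case (P) the same symbols denote intersection cohomology of the minimal, respectively partial minimal, compactification.

Matsushima's formula, or in case (P) the theorems of Borel–Casselman, Looijenga and Saper–Stern, gives
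$$H^{d+j}_{\rm Sh}=\bigoplus_\pi \pi\otimes W^j(\pi).$$
Here $\pi=\pi^p\otimes\pi_p$ runs over finite parts of discrete automorphic representations.

### 1.2. The main theorems

Let $T$ be the centralizer of a maximal split torus of $G$, and put $X_T=X_*(T)_\Gamma$. A smooth character $\chi$ of $T(\mathbb Q_p)$ is *regular* if its stabilizer in the relative Weyl group is trivial. Write $\phi_\chi$ for its $L$-parameter.

Let $V=V_\mu$ be the representation of $\widehat G$ of highest weight $\mu$. Under $\widehat T^\Gamma$ it decomposes as $\bigoplus_{\lambda\in X_T}V_\lambda$. Suppose $\chi$ is regular and $\pi_p$ has Fargues–Scholze parameter $\phi_\chi$. In §4.1 we define integers $m^j_\lambda(\pi)\geq0$ such that, as representations of the local Weil group of the reflex field,
$$W^j(\pi)(d/2)^{\rm ss}\cong\bigoplus_\lambda (V_\lambda\circ\phi_\chi)^{\oplus m^j_\lambda(\pi)}.\tag{1.1}$$
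If the $V_\lambda\circ\phi_\chi$ are pairwise disjoint, then (1.1) determines these integers.

Given $b$, choose a Levi subgroup $M\supset T$ and a basic $b_M\in B(M)$ over $b$ such that $J_{b_M}$ is anisotropic modulo its center. Then $J_{b_M}$ is a minimal Levi subgroup of $J_b$. Let $\nu$ be the negative of the Newton point of $b_M$, and let $P_\nu$ be the parabolic subgroup whose roots are nonnegative on $\nu$. Its modulus character transfers to a character $\delta_b$ of $J_b$. Each parabolic $P\subset P_\nu$ with Levi factor $M$ determines a minimal parabolic of $J_b$, again written $P$.

Fix a Borel subgroup $B_M\supset T$ of $M$. Let $\Delta_M\subset X_T$ be the image of its simple coroots, and put $r=|\Delta_M|$. Let $\lambda_b\in X_T$ be the unique lift of $-\kappa_M(b_M)$ with
$$\lambda_b-\nu=\sum_{\alpha\in\Delta_M}t_\alpha\alpha,\qquad 0<t_\alpha<1.$$
Up to sign and conjugacy, this is the weight in the Chen–Zhu conjecture [ZZ].

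Let $\theta$ be a smooth character of $M^{\rm ab}(\mathbb Q_p)$ such that $\chi=\theta\delta_{B_M}^{-1/2}$ is regular. Let $H^i_b[\theta]$ be the summand of $H^i_b\otimes\delta_b^{-1/2}$ whose constituents have cuspidal support $(J_{b_M},\theta)$.

The constituents of $\mathrm{Ind}_{B_M}^M\chi$ are the generalized Steinberg representations $v_I(\theta)$, $I\subset\Delta_M$. We index them so that $v_\emptyset(\theta)=\theta$ and $v_{\Delta_M}(\theta)=\mathrm{St}\otimes\theta$. Call $\pi_p$ *relevant* if it embeds in $\mathrm{Ind}_P^Gv_I(\theta)$ for some $I$ and some $P\subset P_\nu$ with Levi factor $M$. In that case put
$$\mathrm{Red}(\pi_p)=\text{the socle of }\mathrm{Ind}_P^{J_b}\theta,\qquad n(\pi_p)=r-|I|.$$
We will see that both are independent of choices, and that $\mathrm{Red}(\pi_p)$ is irreducible.

**Theorem 1.2.1.** *For every $b$, every $\theta$ as above and every $i$, there is an isomorphism of $\mathsf G(\mathbb A^{\infty,p})\times J_b(\mathbb Q_p)$-modules*
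$$H^i_b[\theta]\ \cong\bigoplus_{\pi:\ \pi_p\ \mathrm{relevant}}\big(\pi^p\otimes\mathrm{Red}(\pi_p)\big)^{\oplus\, m_{\lambda_b}^{\,i-d_b-n(\pi_p)}(\pi)}.$$

**Corollary 1.2.2.** *Each $H^i_b[\theta]$ is semisimple, and its prime-to-$p$ constituents are automorphic. If $\pi^p$ occurs in $H^{d+j}_{\rm Sh}$ only for $|j|\le a$, then it occurs in $H^i_b[\theta]$ only for $|i-d_b|\le a$. In particular, if $\xi$ has regular highest weight, then $H^i_b[\theta]=0$ for $i\neq d_b$.*

At a fixed level $K^p$, the groups $H^i_b$ are the stalks of the *Igusa sheaf* $\mathcal F$ on the open substack $U_\mu=\mathrm{Bun}_{G,\mu^{-1}}$ of $\mathrm{Bun}_G$ [DHKZ, CHZ]. Our second theorem concerns the sheaf itself.

Let $P$ be any parabolic subgroup, with Levi factor $L\supset T$, and let $\theta$ now be a character of $L^{\rm ab}(\mathbb Q_p)$. Assume that $\chi=\theta\delta_{B_L}^{-1/2}$ is regular and that $\pi_\psi=\mathrm{Ind}_P^G\theta$ is irreducible. Irreducibility is automatic for unitary $\theta$. Here $\psi$ stands for the Arthur parameter given by $\theta$ and the principal $\mathrm{SL}_2$ of $\widehat L$.

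For $\eta\in\pi_1(L)_\Gamma$, let $\mathcal E^\eta$ be the geometric Eisenstein series of the rank one local system $\theta$ on the degree $\eta$ component of $\mathrm{Bun}_L$. The sum of the $\mathcal E^\eta$ is a Hecke eigensheaf with eigenvalue $\psi$, the $\mathrm{SL}_2$ contributing cohomological shifts (Proposition 3.5.1).

**Theorem 1.2.3.** *Let $\mathfrak m$ be a maximal ideal of the unramified Hecke algebra away from $p$ and the level. Consider those $\pi$ in $(H^*_{\rm Sh})^{K^p}_{\mathfrak m}$ for which $\pi_p$ has parameter $\phi_\chi$, and assume that they all have $\pi_p\cong\pi_\psi$. Then there are integers $m_\eta(\pi)\ge0$ such that the part of $\mathcal F$ belonging to $\mathfrak m$ and $\phi_\chi$ is*
$$\mathcal F_{\mathfrak m,\chi}\ \cong\ \bigoplus_\pi\bigoplus_\eta\ (\pi^p)^{K^p}\otimes\big(\mathcal E^\eta|_{U_\mu}\big)^{\oplus m_\eta(\pi)}.$$
*If $\lambda$ is a weight of $V$ over $\eta$, then $m^j_\lambda(\pi)$ equals $m_\eta(\pi)$ for $j=-\langle2\rho_{B_L},\lambda\rangle$, and is zero otherwise.*

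So the Arthur $\mathrm{SL}_2$ visible at the single prime $p$ governs the cohomological grading of $W^*(\pi)$.

*Remark 1.2.4.* The hypothesis on $\mathfrak m$ is a form of strong multiplicity one, predicted by Arthur's conjectures. For the unitary groups of [HT] at primes split in the imaginary quadratic field, it follows from base change [HT, §VI.2]. Theorem 1.2.1 does not need it.

If $\pi$ has an associated Galois representation with regular Hodge–Tate weights, then $\chi$ is regular at a set of primes of positive density, by the theorems of Sen and Chebotarev. We prove nothing about non-regular $\chi$, and Theorem 1.2.1 says nothing about other cuspidal supports.

### 1.3. Sketch of proof

The cohomology of the Shimura variety is the stalk of the Hecke transform $T_V\mathcal F$ at the trivial bundle. We invert this relation.

At a regular parameter, $T_V$ breaks into invertible functors $\mathrm{Act}_\lambda$. Such functors have been used at supercuspidal and generic parameters [FS, Ng, Zo]. We show that they commute with constant terms. This gives a numerical test for a sheaf to be supported on semistable bundles.

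The key point is that $\mathrm{Act}_{\lambda_b}$ turns the character $\theta$ of $J_{b_M}$ into the Steinberg representation of $M$, both extended by zero, with no contribution from unstable bundles. To prove it we place the $2^r$ generalized Steinberg representations at the vertices of a cube and use convexity of the numerical test. For $b_M$ of slope $1/n$, this is closely related to Dat's study of the Drinfeld and Lubin–Tate towers [Da]. Theorem 1.2.1 follows, because hard Lefschetz splits the cohomology complex of the Shimura variety.

For Theorem 1.2.3 we prove that at a regular parameter a nonzero sheaf on $U_\mu$ has a nonzero Hecke transform at the trivial bundle. This uses the Lefschetz formula of Hansen–Kaletha–Weinstein.

### 1.4. A guide for the reader

Section 2 constructs the functors $\mathrm{Act}_\lambda$, and can be skipped by a reader who accepts Proposition 2.3.1. Section 3 is purely local; its core is Proposition 3.2.2. Shimura varieties return in Section 4. Subsections 3.4 and 3.5 are needed only for Theorem 1.2.3.

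### 1.5. Notation and conventions

Coefficients lie in $\Lambda=\overline{\mathbb Q}_\ell\cong\mathbb C$. We write $\Gamma$ and $W_p$ for the Galois and Weil groups of $\mathbb Q_p$, and $\Omega$ for the relative Weyl group. All Levi and parabolic subgroups of $G$ contain $T$.

For $P=MN$, put $X_M=\pi_1(M)_\Gamma$ and let $2\rho_P$ be the sum of the roots in $N$. The set $\Delta_M$ is a basis of $\ker(X_T\to X_M)$, and $\ker(X_M\to X_G)$ is torsion-free. The functors $\mathrm{Ind}_P$ and $\mathrm{Jac}_P$ are normalized.

We use the six-functor formalism of [HHS] and [HM, §4.1], which on $\mathrm{Bun}_G$ gives the category of [FS]. Hecke operators are normalized as in [DHKZ]. A sheaf is ULA if and only if its stalks are admissible complexes.

## 2. Preliminaries

In Sections 2 and 3, $G$ is any quasi-split reductive group over $\mathbb Q_p$, and $\mu$ is any dominant cocharacter.

### 2.1. Bundles and constant terms

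**2.1.1. Degrees and slopes.** The *degree* and *slope* of a bundle are the negatives of its Kottwitz and Newton invariants. For $\eta\in X_M$, let $A^\eta$ be the restriction of a sheaf $A$ to the degree $\eta$ component of $\mathrm{Bun}_M$. Let $i_\eta$ be the open inclusion of the semistable point of that component. This point has automorphism group $J_\eta$ and slope $\nu_\eta$. Thus $i_0$ is the inclusion of the trivial bundle.

For $\gamma\in X_T$, let $U_\gamma\subset\mathrm{Bun}_G$ be the open set of bundles of degree $\gamma$ whose slope lies in the convex hull of $\Omega\gamma$. This agrees with the earlier meaning of $U_\mu$.

Consider a $P$-bundle whose Levi quotient has degree $\eta$ and class $b'\in B(M)$. Let $b''\in B(G)$ be the class of the induced $G$-bundle, and let $\nu''$ be its slope, taken dominant for a Borel subgroup in $P$. The Harder–Narasimhan inequality [CFS, §1] and semicontinuity give the following.

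- (HN1) $\langle2\rho_Q,\eta\rangle\le\langle2\rho_Q,\nu''\rangle$ for each maximal parabolic $Q\supset P$.
- (HN2) Suppose $P\subset P_{\nu_\eta}$, and let $b\in B(G)$ be induced by the semistable $M$-bundle of degree $\eta$. Then $b\le b''\le b'$ in $B(G)$, and $b=b''$ only if $b'$ is basic.

**2.1.2. The functors.** Let $\mathrm{CT}_P$ and $\mathrm{Eis}_P$ be the normalized functors $\mathrm{CT}_{P!}$ and $\mathrm{Eis}_{P!}$ of [HHS]. They are defined by pulling back to $\mathrm{Bun}_P$, tensoring with an invertible sheaf $\mathrm{IC}$, and pushing forward. They are transitive and commute with colimits. By the main theorem of [HHS], $\mathrm{Eis}_P$ is left adjoint to $\mathrm{CT}_{\overline P}$, and both preserve ULA objects, component by component.

Put $A_b=i_b^*A\otimes\delta_b^{-1/2}[d_b]$. In the situation of (HN2),
$$i_\eta^*\mathrm{CT}_P(A)=\mathrm{Jac}_P(A_b),\qquad \mathrm{Eis}_P(i_{\eta!}\rho)=i_{b!}\big(\mathrm{Ind}^{J_b}_P\rho\otimes\delta_b^{1/2}\big)[-d_b];\tag{2.1}$$
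see [HI]. Up to conjugacy, all parabolics of $J_b$ arise in this way. By (HN2) we also have
$$\mathrm{CT}_P(i_{0!}\sigma)^0=i_{0!}\mathrm{Jac}_P\sigma,\qquad i_0^*\mathrm{Eis}_P(A^0)=\mathrm{Ind}_P(i_0^*A).\tag{2.2}$$

A character $\theta$ of $G^{\rm ab}(\mathbb Q_p)$ defines a rank one local system $\mathcal L_\theta$ on $\mathrm{Bun}_G$. The fibers of $\mathrm{Bun}_P\to\mathrm{Bun}_M$ are smooth with trivial homology, so
$$\mathrm{CT}_P(\mathcal L_\theta)^\eta=\mathcal L^\eta_{\theta\delta_P^{-1/2}}[\langle2\rho_P,\eta\rangle].\tag{2.3}$$

Let $\rho_0$ be an irreducible representation. Call a complex *$\rho_0$-isotypic* if its total cohomology has finite length and all its constituents are $\rho_0$.

**Lemma 2.1.3.** *Let $\rho\ne0$ be $\rho_0$-isotypic.*

1. *Let $F$ be an exact functor to a derived category. If $F(\rho_0)$ is nonzero and bounded below, then $F(\rho)\neq0$.*
2. *If $\mathrm{End}(\rho)=\Lambda$ and $\rho$ has no negative self-extensions, then $\rho$ is a shift of $\rho_0$.*

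*Proof.* Choose $\rho_0[-a]\to\rho$ injective on the lowest cohomology, and $\rho\to\rho_0[-c]$ surjective on the highest. The cone of the first map is built from the $\rho_0[-k]$ with $k\geq a$. Hence the lowest cohomology of $F(\rho_0)[-a]$ injects into that of $F(\rho)$, which proves (1). The two maps compose to a nonzero map $\rho\to\rho[a-c]$. In (2) this forces $a=c$ and forces the composite to be invertible. ∎

### 2.2. Constant terms and Hecke operators

The next statement adapts an argument of Braverman–Gaitsgory [BG]. The Borel case is due to Hamann [Ham], and the general case is announced in [HHS]. We include a proof.

**Proposition 2.2.1.** *Let $V$ be a representation of $({}^LG)^I$, for a finite set $I$. Let $V=\bigoplus_jV_j$ be its decomposition under the diagonal central cocharacter $2\rho_P$ of $\widehat M^I$. Then $\mathrm{CT}_P\circ T_V$ has a finite $W_p^I$-equivariant filtration with graded pieces $T_{V_j}\circ\mathrm{CT}_P$. The filtration is compatible with fusion. After fusing all legs and forgetting the Weil action, it is functorial for $\widehat G$-linear maps. Likewise $T_V\circ\mathrm{Eis}_P$ is filtered by the $\mathrm{Eis}_P\circ T_{V_j}$.*

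*Proof.* Let $\mathrm{Hck}_G$ classify modifications with legs indexed by $I$, so that $T_VA=h_{2!}(h_1^*A\otimes\mathcal S_V)$. Put $Y=\mathrm{Hck}_G\times_{h_2}\mathrm{Bun}_P$. By base change, $\mathrm{CT}_PT_VA$ is the pushforward from $Y$ of $h_1^*A\otimes\mathcal S_V\otimes\mathrm{IC}_2$. The subscript records which $P$-bundle is used to pull back $\mathrm{IC}$.

Over $\mathrm{Bun}_P$, the stack $Y$ is a twisted form of the Beilinson–Drinfeld Grassmannian. The latter is stratified by the pieces of $\mathrm{Gr}_P$ on which the total degree pairs to $j$ with $2\rho_P$, and closures are ordered by $j$ [FS, §VI.3]. This stratification is $L^+P$-stable. It therefore stratifies $Y$ by the corresponding pieces of $\mathrm{Hck}_P$, and excision gives the filtration.

The map
$$f:\mathrm{Hck}_P\to\mathrm{Bun}_P\times_{\mathrm{Bun}_M,h_1}\mathrm{Hck}_M$$
is a twisted form of $\mathrm{Gr}_P\to\mathrm{Gr}_M$. So $f_!\mathcal S_V$ is the pullback of the Satake constant term of $\mathcal S_V$. On the $j$-th piece this is $\mathcal S_{V_j}$, up to a shift and a half-integral Tate twist [FS, §§VI.7, VI.11, IX.7]. These cancel against the difference between $\mathrm{IC}_2$ and $\mathrm{IC}_1$, as $\mathrm{IC}$ is a square root of the dualizing complex [HI]. Thus
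$$f_!(\mathcal S_V\otimes\mathrm{IC}_2)=\mathcal S_{V_j}\otimes\mathrm{IC}_1.$$
Base change along $\mathrm{Bun}_P\to\mathrm{Bun}_M$ now identifies the graded piece with $T_{V_j}\mathrm{CT}_PA$.

The construction takes place over $(\mathrm{Div}^1)^I$, commutes with base change there, and is functorial in $\mathcal S_V$. The Satake constant term is compatible with fusion [FS, §VI.9]. This gives the stated compatibilities. For $\mathrm{Eis}_P$, exchange $h_1$ and $h_2$. ∎

### 2.3. Regular parameters

Let $\chi$ be regular. The centralizer $S$ of $\phi_\chi$ in $\widehat G$ is $\widehat T^\Gamma$. Indeed, $S$ is reductive with maximal torus $(\widehat T^\Gamma)^\circ$. The normalizer of this torus in $S$, modulo $\widehat T^\Gamma$, embeds in the stabilizer of $\chi$ in $\Omega$. Hence $X^*(S)=X_T$.

Let $D_\chi(G)\subset D(\mathrm{Bun}_G)$ consist of those $A$ with $A[f^{-1}]=0$ for every excursion operator $f$ vanishing at $\phi_\chi$. The inclusion has a right adjoint $A\mapsto A_\chi$, given by local cohomology. It commutes with stalks and Hecke operators, and on admissible complexes it selects a direct summand. Write $\mathrm{CT}_P^\chi$ and $\mathrm{Jac}_P^\chi$ for $\mathrm{CT}_P$ and $\mathrm{Jac}_P$ followed by this functor for $M$.

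**Proposition 2.3.1.** *There are autoequivalences $\mathrm{Act}_\lambda$ of $D_\chi(G)$, for $\lambda\in X_T$, with the following properties.*

1. *$\mathrm{Act}_\lambda\mathrm{Act}_{\lambda'}\cong\mathrm{Act}_{\lambda+\lambda'}$, and $\mathrm{Act}_\lambda$ lowers degrees by $\lambda$.*
2. *$T_V\cong\bigoplus_\lambda\mathrm{Act}_\lambda\otimes V_\lambda$ for every representation $V$ of $\widehat G$. In particular, $\mathrm{Act}_\lambda$ preserves compact objects and ULA objects.*
3. *$\mathrm{Act}_\lambda$ commutes with $\mathrm{CT}_P^\chi$ and with $\mathrm{Eis}_P:D_\chi(M)\to D_\chi(G)$.*

*Proof.* Let $Z$ be the connected component of $\phi_\chi$ in the scheme of parameters. Through the spectral action [FS, Cor. X.1.3], the algebra
$$\mathcal A_V=(\mathcal O(Z)\otimes\mathrm{End}\,V)^{\widehat G}$$
acts on $T_V$. It is finite over $\mathcal O(Z)^{\widehat G}$. The orbit of $\phi_\chi$ is closed, so evaluation at $\phi_\chi$ is a surjection $\mathcal A_V\to\mathrm{End}_S(V)$. The same holds for maps between two different representations. By Cayley–Hamilton, elements of the kernel are topologically nilpotent in the completion $\widehat{\mathcal A}_V$ at $\phi_\chi$.

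Consider the formal completion of $[Z/\widehat G]$ along the parameters with semisimplification $\phi_\chi$. Its vector bundles act on $D_\chi(G)$. By the previous paragraph, idempotents and isomorphisms lift from $\mathrm{Rep}(S)$ to the category of summands of the bundles $V$. Thus each $\lambda$ lifts to a line bundle in that category, unique up to isomorphism. Let $\mathrm{Act}_\lambda$ be its action. Then (1) and (2) hold.

For (3), take $V$ to be a representation of ${}^LG$. By the Peter–Weyl theorem, $\mathcal A_V$ is spanned by composites
$$V\to V'\xrightarrow{\ \gamma\ }V'\to V.$$
Here $V'$ is a representation of some $({}^LG)^I$, $\gamma\in W_p^I$, and the outer maps are linear for the diagonal $\widehat G$. By Proposition 2.2.1, each $e\in\mathcal A_V$ therefore lifts to an endomorphism of the filtered functor $\mathrm{CT}_PT_V$. On the graded pieces it acts through its restriction to parameters of $M$. The same holds for $\mathrm{Eis}_P$. Taking $V$ trivial shows that both functors commute with excursion operators.

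Now choose $V$ and $e$ so that $e(\phi_\chi)$ is a projection onto a line in $V_\lambda$. The formal bundle $V$ splits into the line bundle of $\lambda$, where $e$ is invertible, and a complement where $e$ is topologically nilpotent. Hence $\mathrm{Act}_\lambda A=(T_VA)[e^{-1}]$. Invert $e$ in the filtered object $\mathrm{CT}_P^\chi T_VA$. All graded pieces but one vanish, and the remaining one is $\mathrm{Act}_\lambda\mathrm{CT}^\chi_PA$. The argument for $\mathrm{Eis}_P$ is identical. ∎

For $G=T$, the functor $\mathrm{Act}_\lambda$ simply translates the components of $\mathrm{Bun}_T$.

The semisimple parameters of $M$ over $\phi_\chi$ are the $\phi_{w\chi}$, $w\in\Omega$. So for $A\in D_\chi(G)$, the sheaf $\mathrm{CT}_PA$ is a direct sum of conjugates of sheaves $\mathrm{CT}^\chi_{P'}A$, with $P'$ conjugate to $P$.

Put $H_\lambda(A)=i_0^*\mathrm{Act}_\lambda A$. By (2.1),
$$H_\lambda(\mathrm{CT}^\chi_PA)=\mathrm{Jac}^\chi_PH_\lambda(A).\tag{2.4}$$

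**Lemma 2.3.2.** *Let $A$ and $i_{0!}\sigma$ lie in $D_\chi(G)$.*

1. *$A$ is supported on the semistable locus if and only if $\mathrm{CT}_Q^\chi(A)^\eta=0$ for all maximal $Q$ and all $\eta$ with $\langle2\rho_Q,\eta\rangle>0$.*
2. *$\mathrm{Act}_{-\gamma}i_{0!}\sigma$ is supported on $U_\gamma$. If $A|_{U_\gamma}=0$, then $H_\gamma(A)=0$.*

*Proof.* Necessity in (1) is (HN1). Suppose $A_b\ne0$. By (2.1), for some conjugate $\nu$ of the slope of $b$, the sheaf $\mathrm{CT}^\chi_{P_\nu}A$ is nonzero in a degree of slope $\nu$. By transitivity, $\mathrm{CT}^\chi_QA$ is nonzero in the corresponding degree for each maximal $Q\supset P_\nu$. If $b$ is not basic, such a $Q$ exists and $\langle2\rho_Q,\nu\rangle>0$. This proves (1).

For $A=\mathrm{Act}_{-\gamma}i_{0!}\sigma$, the same argument and Proposition 2.3.1(3) give $\langle2\rho_Q,\nu\rangle\le\langle2\rho_Q,\gamma\rangle$ for all maximal $Q\supset P_\nu$. Hence $b\in U_\gamma$. The last assertion follows by adjunction. ∎

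### 2.4. Weights

From now on, a *weight* of a representation means a weight for $\widehat T^\Gamma$.

**Lemma 2.4.1.** *Suppose the semistable $M$-bundle of degree $\eta$ induces a point of $U_\mu$. Then every $M$-minuscule lift of $\eta$ to $X_T$ is a weight of $V_\mu$. Any two weights of $V_\mu$ over $\eta$ are joined by a chain of weights with steps in $\pm\Delta_M$.*

*Proof.* Apply highest weight theory for $\widehat G^\Gamma$, whose simple roots are $\Delta_G$. It shows that the weights of $V_\mu$ are the elements of $\mu+\mathbb Z\Delta_G$ lying over the convex hull of $\Omega\mu$.

Gashi's theorem [Ga], applied to this root system, states the following. If the $M$-central projection of an element of $\mu+\mathbb Z\Delta_G$ lies in the hull, then so does some translate of that element by $\mathbb Z\Delta_M$. Hence the set of weights over $\eta$ is nonempty.

This set is a union of weight sets of irreducible $\widehat M^\Gamma$-modules. Each of these is connected in the stated sense and contains all minuscule lifts of $\eta$. ∎

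## 3. Stalks at regular parameters

### 3.1. Rank one local systems

In §§3.1–3.2, fix a Borel subgroup $B$ and a character $\theta$ of $G^{\rm ab}(\mathbb Q_p)$. Take $\chi=\theta\delta_B^{-1/2}$, which is regular. Write $\Delta=\Delta_G$ and $\mathcal L=\mathcal L_\theta$. Later these results will be applied to Levi subgroups.

**Lemma 3.1.1.** *The sheaf $\mathcal L$ lies in $D_\chi(G)$, and*
$$\mathrm{Act}_\lambda\mathcal L^\eta\cong\mathcal L^{\eta-\lambda}[\langle2\rho_B,\lambda\rangle].$$
*For a representation $V$ of ${}^LG$, there is a $W_p$-equivariant isomorphism*
$$T_V\mathcal L^\eta\cong\bigoplus_\lambda\mathcal L^{\eta-\lambda}\boxtimes(V_\lambda\circ\phi_\chi)[\langle2\rho_B,\lambda\rangle].$$

*Proof.* Since $\mathrm{End}(\mathcal L^\eta)=\Lambda$, excursion operators act on $\mathcal L^\eta$ by scalars. Formula (2.3) for $P=B$ shows that these scalars are their values at $\phi_\chi$.

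The sheaf $T_V\mathcal L$ is $\mathcal L$ tensored with a twisted form of $R\Gamma(\mathrm{Gr}_G,\mathcal S_V)$. By hard Lefschetz it is the direct sum of its cohomology sheaves. These are copies of $\mathcal L$ with a semisimple Weil action. So the summand $\mathrm{Act}_\lambda\mathcal L^\eta$ is a sum of shifts of $\mathcal L^{\eta-\lambda}$. Applying $\mathrm{CT}^\chi_B$ and (2.3) shows that there is exactly one term, with the stated shift. The Weil group acts through $\widehat{\mathcal A}_V$, whose simple modules are the $V_\lambda$. This identifies the Weil action. ∎

**Lemma 3.1.2.** *Let $\gamma\in X_T$. The map*
$$\mathrm{Act}_{-\gamma}i_{\eta!}\theta\to\mathrm{Act}_{-\gamma}\mathcal L^\eta=\mathcal L^{\eta+\gamma}[-\langle2\rho_B,\gamma\rangle]$$
*is an isomorphism at each point whose dominant slope $\nu$ satisfies $\langle2\rho_Q,\nu\rangle\le\langle2\rho_Q,\gamma\rangle$ for all maximal $Q\supset B$. In particular, for dominant $\gamma$, the sheaf $\mathrm{Act}_{-\gamma}i_{0!}\theta[\langle2\rho_B,\gamma\rangle]$ is the extension by zero of $\mathcal L|_{U_\gamma}$.*

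*Proof.* The cone of $i_{\eta!}\theta\to\mathcal L^\eta$ is a filtered colimit of successive extensions of the sheaves $i_{b!}i_b^*\mathcal L$, with $b$ not basic. By (2.1), each of these is $\mathrm{Eis}_P(A)$ for a proper $P\supset B$ and some $A\in D_\chi(M)$. The degree $\eta'$ of $A$ satisfies $\langle2\rho_Q,\eta'\rangle>0$ for maximal $Q\supset P$.

The functor $\mathrm{Act}_{-\gamma}$ replaces $\eta'$ by $\eta'+\gamma$. By (HN1), the result is supported where $\langle2\rho_Q,\nu\rangle>\langle2\rho_Q,\gamma\rangle$. This proves the first assertion. The second follows with Lemma 2.3.2(2). ∎

### 3.2. From anisotropic groups to the Steinberg representation

Say that $G$ is *of linear type* if $G_{\rm ad}$ is a product of groups $\mathrm{Res}_{F/\mathbb Q_p}\mathrm{PGL}_n$.

**Lemma 3.2.1.** *Assume that $G$ is of linear type or of relative semisimple rank one. Let $\alpha\in\Delta$ and $i_{0!}\sigma\in D_\chi(G)$. Suppose $\mathrm{Jac}_Q^\chi\sigma=0$ for all maximal $Q$ with $\langle2\rho_Q,\alpha\rangle<0$. Then $\mathrm{Act}_\alpha i_{0!}\sigma=i_{0!}\sigma'$ for a complex $\sigma'$. Moreover $\mathrm{Jac}^\chi_Q\sigma'=0$ for all maximal $Q$ with $\langle2\rho_Q,\alpha\rangle>0$.*

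*Proof.* Let $Q$ be maximal with Levi factor $M$. Identify $\ker(X_M\to X_G)$ with $\mathbb Z$, with sign given by $2\rho_Q$. By the assumption on $G$, the image $a$ of $\alpha$ lies in $\{0,\pm1\}$.

The degree $n$ part of $\mathrm{CT}^\chi_Q\mathrm{Act}_\alpha i_{0!}\sigma$ is $\mathrm{Act}_\alpha$ applied to the degree $n+a$ part of $\mathrm{CT}^\chi_Qi_{0!}\sigma$. It vanishes when $n+a>0$. It also vanishes when $(n,a)=(1,-1)$, by (2.2) and the hypothesis. Now use Lemma 2.3.2(1). The last assertion is the case $(n,a)=(0,1)$. ∎

We use three facts about the representations $v_I=v_I(\theta)$.

- (a) The character $\chi$ occurs in $\mathrm{Jac}_{B'}v_I$ if and only if $I$ is the set of $\alpha\in\Delta$ that are negative for the Borel subgroup $B'$ [Ro].
- (b) The lowest degree in which $\mathrm{Ext}^*(v_I,\theta)$ is nonzero is $|I|$ [Or].
- (c) If $G$ is of linear type, every irreducible representation with parameter $\phi_\chi$ is some $v_I$.

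Fact (c) follows from [FS, Thm. I.9.6], which gives compatibility of parameters with induction, central isogenies, products, Weil restriction and the classical correspondence for $\mathrm{GL}_n$. Passing through simply connected covers, one sees that no supercuspidal representation of a Levi subgroup other than $T$ has a parameter factoring through ${}^LT$.

Now let $\eta\in X_G$ be such that $J_\eta$ is anisotropic modulo its center. Then $G$ is of linear type, and on each factor $\eta$ gives a unit $k\in\mathbb Z/n$. Let $\lambda\in X_T$ be the lift of $\eta$ with
$$\lambda-\nu_\eta=\sum t_\alpha\alpha,\qquad 0<t_\alpha<1.$$
Put $r=|\Delta|$, $\alpha_I=\sum_{\alpha\in I}\alpha$ and $\lambda^-=\lambda-\alpha_\Delta$.

On each factor, the partial sums of the coordinates of $\lambda$ and $\lambda^-$ are $\lceil ik/n\rceil$ and $\lfloor ik/n\rfloor$. So both are minuscule. The $t_\alpha$ are a permutation of $1/n,\dots,(n-1)/n$, which gives $\langle2\rho_B,\lambda^-\rangle=-r$.

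**Proposition 3.2.2.** *For every $I\subset\Delta$:*

1. $\mathrm{Act}_{\alpha_I}i_{0!}\theta\cong i_{0!}v_I[|I|]$;
2. $\mathrm{Act}_{\lambda^-}i_{\eta!}\theta\cong i_{0!}\theta[-r]$, *and* $\mathrm{Act}_\lambda i_{\eta!}\theta\cong i_{0!}(\mathrm{St}\otimes\theta)$;
3. $i_\eta^*\mathrm{Act}_{-\lambda}i_{0!}v_I\cong\theta[|I|-r]$.

*Proof.* Every sheaf $\mathrm{Act}_\gamma i_{0!}\theta$ is compact and ULA, so its stalks have finite length. Its endomorphism ring is $\Lambda$, and it has no negative self-extensions.

(1) We first show by induction on $|I|$ that the left side is a shift of $i_{0!}v_I$. Let $\alpha\notin I$. By (a), Lemma 3.2.1 applies to $v_I$, so $\mathrm{Act}_\alpha i_{0!}v_I=i_{0!}\sigma'$. By (c), each constituent of $\sigma'$ is some $v_J$.

The Borel subgroups attached to $J$ in (a) fill a cone with a wall on the hyperplane of $\alpha$. So we can choose one of them, $B'$, for which $\pm\alpha$ is simple. Let $P\supset B'$ have as Levi factor the rank one subgroup attached to $\alpha$. By (2.2),
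$$0\neq\mathrm{Jac}_P^\chi\sigma'=i_0^*\mathrm{Act}_\alpha i_{0!}\mathrm{Jac}^\chi_Pv_I.$$
Thus $\mathrm{Jac}^\chi_Pv_I\neq0$, and (a) gives $J\smallsetminus\{\alpha\}=I$.

If $\alpha\notin J$, some maximal $Q\supset B'$ has $\langle2\rho_Q,\alpha\rangle>0$ and $\mathrm{Jac}_Q^\chi v_J\neq0$. This contradicts Lemma 3.2.1. So $\sigma'$ is $v_{I\cup\{\alpha\}}$-isotypic, and Lemma 2.1.3(2) completes the induction.

To find the shift, use Lemma 3.1.2:
$$R\mathrm{Hom}(\mathrm{Act}_{\alpha_I}i_{0!}\theta,\ i_{0!}\theta)=R\mathrm{Hom}(\theta,\ i_0^*\mathrm{Act}_{-\alpha_I}i_{0!}\theta)=R\mathrm{Hom}(\theta,\theta)[-2|I|].$$
Comparing lowest degrees with (b) shows that the shift is $|I|$.

(2) By Lemma 2.3.2(1), $\mathrm{Act}_\gamma i_{0!}\theta$ is supported on the semistable locus if and only if
$$\langle2\rho_Q,\gamma\rangle\geq\langle2\rho_Q,\eta'\rangle\quad\text{whenever $Q$ is maximal and }\mathrm{CT}^\chi_Q(i_{0!}\theta)^{\eta'}\neq0.$$
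These inequalities define a convex subset of $X_T\otimes\mathbb Q$ that is stable under central translations. By (1) it contains every vertex $\alpha_I$ of the cube $\sum_\alpha[0,1]\alpha$. It therefore contains
$$-\lambda^-=-\nu_\eta+\sum(1-t_\alpha)\alpha.$$

Hence $\mathrm{Act}_{-\lambda^-}i_{0!}\theta=i_{\eta!}\rho$ for an indecomposable complex $\rho$. By Lemma 3.1.1,
$$R\mathrm{Hom}_{J_\eta}(\rho,\theta[r])=R\mathrm{Hom}(i_{0!}\theta,\mathcal L^0)=R\mathrm{Hom}_G(\theta,\theta).$$
Since $J_\eta$ is compact modulo its center, there are no extensions between its distinct irreducible representations. So $\rho$ is $\theta$-isotypic, and by Lemma 2.1.3(2) it is a shift of $\theta$. Comparing lowest degrees gives $\rho=\theta[r]$. This is the first isomorphism. The second follows from (1) with $I=\Delta$.

(3) By (1) and (2),
$$\mathrm{Act}_{-\lambda}i_{0!}v_I=\mathrm{Act}_{-\alpha_{\Delta\smallsetminus I}}i_{\eta!}\theta[r-|I|].$$
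By Lemma 3.1.2, its stalk at $i_\eta$ is $\theta[r-|I|-2(r-|I|)]$. ∎

### 3.3. The stalk formula

We return to a general $G$. Let $b,M,\nu,\theta,\chi$ and $\lambda=\lambda_b$ be as in Theorem 1.2.1, and let $\eta\in X_M$ be the degree of $b_M$. For a ULA sheaf $A$, let $A_b[\theta]$ be the summand of $A_b$ with cuspidal support $(J_\eta,\theta)$. For an admissible complex $\sigma$ with $i_{0!}\sigma\in D_\chi(G)$, put
$$\mathcal R(\sigma)=(\mathrm{Act}_{-\lambda}i_{0!}\sigma)_b[\theta].$$

**Theorem 3.3.1.** *For ULA sheaves $A$ on $\mathrm{Bun}_G$, there is a natural isomorphism*
$$A_b[\theta]\cong\mathcal R\big(H_\lambda(A_\chi)\big).$$
*Let $\pi$ be irreducible with parameter $\phi_\chi$. If $\pi$ is not relevant, then $\mathcal R(\pi)=0$. If it is relevant, then $\mathrm{Red}(\pi)$ and $n(\pi)$ are well defined, $\mathrm{Red}(\pi)$ is irreducible, and*
$$\mathcal R(\pi)=\mathrm{Red}(\pi)[-n(\pi)].$$

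*Proof.* Let $P\subset P_\nu$ have Levi factor $M$. The sheaf $i_{\eta!}\theta$ lies in $D_\chi(M)$. By (2.1), Proposition 3.2.2(2) and (2.4), every sheaf $C$ satisfies
$$R\mathrm{Hom}_{J_\eta}(\theta,\mathrm{Jac}_PC_b)=R\mathrm{Hom}(i_{\eta!}\theta,\mathrm{CT}_P^\chi C_\chi)=R\mathrm{Hom}_M(\mathrm{St}\otimes\theta,\ \mathrm{Jac}_P H_\lambda C_\chi).\tag{3.1}$$
Take for $C$ the cone of the counit $\mathrm{Act}_{-\lambda}i_{0!}H_\lambda(A_\chi)\to A$. Then $H_\lambda C_\chi=0$, so $\theta$ occurs in none of the $\mathrm{Jac}_PC_b$. Hence $C_b[\theta]=0$, which proves the first assertion.

Now let $\pi$ be irreducible. By (2.1) and (2.2), the $\theta$-part of $\mathrm{Jac}_P\mathcal R(\pi)$ is the $\theta$-part of
$$i_\eta^*\mathrm{Act}_{-\lambda}i_{0!}\mathrm{Jac}^\chi_P\pi.$$
By (c), this vanishes unless $\pi$ is a constituent of the principal series of $\chi$. So assume that it is.

That principal series is multiplicity-free. Hence $\pi$ occurs in $\mathrm{Ind}_Pv_I$ for exactly one $I$, which is independent of $P$. By regularity and the geometric lemma, $\mathrm{Jac}_{P'}^\chi\mathrm{Ind}_Pv_I=v_I$ for every $P'$ with Levi factor $M$. Therefore $\mathrm{Ind}_Pv_I$ has an irreducible socle, and $\mathrm{Jac}^\chi_P\pi$ is $v_I$ or zero according as $\pi$ is that socle or not.

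By Proposition 3.2.2(3), $\mathcal R(\pi)=\rho[|I|-r]$ for a representation $\rho$. The character $\theta$ occurs once in $\mathrm{Jac}_P\rho$ if $\pi\subset\mathrm{Ind}_Pv_I$, and does not occur otherwise. In particular $\rho=0$ if $\pi$ is not relevant.

Suppose that $\pi$ embeds in both $\mathrm{Ind}_Pv_I$ and $\mathrm{Ind}_{P'}v_I$, with $P,P'\subset P_\nu$. Frobenius reciprocity gives a map between these two modules that is nonzero on the socle $\pi$. It is injective, and it is an isomorphism because the lengths agree. Apply $\mathrm{Act}_{-\lambda^--\alpha_I}\,i_{0!}$ to it. By (2.1) and Proposition 3.2.2, we obtain
$$\mathrm{Ind}^{J_b}_P\theta\cong\mathrm{Ind}^{J_b}_{P'}\theta.$$

The groups $J_\eta$ and $M$ have the same image in $M^{\rm ab}(\mathbb Q_p)$, so regularity of $\chi$ makes $\theta$ regular for $J_b$. Thus the common socle $\mathrm{Red}(\pi)$ is irreducible. Every constituent of $\rho$ has $\theta$ in one of its Jacquet modules, hence equals $\mathrm{Red}(\pi)$. The multiplicity of $\theta$ shows that $\rho$ has length one. ∎

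### 3.4. Conservativity

**Proposition 3.4.1.** *Let $\chi$ be regular and let $A\in D_\chi(G)$ be ULA. If $H_\lambda(A)=0$ for all weights $\lambda$ of $V_\mu$, then $A|_{U_\mu}=0$.*

*Proof.* Suppose not, and choose $b\in B(G,\mu^{-1})$ maximal with $A_b\neq0$. Choose $(M,\eta,P)$ as in (2.1), with $M$ minimal such that $\mathrm{Jac}_PA_b\neq0$. Put $A'=\mathrm{CT}_P^\chi A$. After conjugating, we may assume that $\rho=i_\eta^*A'$ is nonzero. By minimality of $M$, its cohomology is supercuspidal.

By Lemma 2.4.1, $V_\mu|_{\widehat M}$ has an irreducible constituent $V'$ whose weights lie over $\eta$. Let $\mu'$ be its highest weight. By (2.4), $i_0^*T_{V'}A'=0$.

Let $b'\in B(M,\mu'^{-1})$ be non-basic. Its image in $B(G)$ lies in $B(G,\mu^{-1})$. By (HN2), each $P$-bundle over $b'$ induces a class $b''\in B(G,\mu^{-1})$ with $b''>b$. So $A'$ vanishes at $b'$, by maximality of $b$. It follows that
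$$i_0^*T_{V'}i_{\eta!}\rho=0.$$
Pass to an isotypic summand of $\rho$ and use Lemma 2.1.3(1). We get the same vanishing for an irreducible supercuspidal representation $\rho_0$.

Now apply [HKW, Thm. 6.5.2] together with Verdier duality. On the strongly regular elements $g$ of an elliptic maximal torus $T'\subset M$, the character of $i_0^*T_{V'}i_{\eta!}\rho_0$ is
$$\pm\sum_{k=1}^{\dim V'}\Theta_{\rho_0}(j_k(g)),$$
for certain embeddings $j_k:T'\to J_\eta$.

Take $g=\exp(t^2Y)$ with $t$ small. By Harish-Chandra's local character expansion, this sum is a polynomial in $|t|^{-1}$ with constant term $\dim V'\cdot c_0(\rho_0)$. For a supercuspidal representation, $c_0$ is a nonzero multiple of the formal degree [HC, Thms. 16.2, 22.3]. So the character is nonzero, a contradiction. ∎

### 3.5. Eigensheaves

Let $P,L,\theta,\chi$ and $\pi=\pi_\psi$ be as in Theorem 1.2.3. Put $\mathcal E^\eta=\mathrm{Eis}_P(\mathcal L_\theta^\eta)$ and $h(\lambda)=\langle2\rho_{B_L},\lambda\rangle$. Write $U^L_\gamma$ for the open sets of §2.1.1 in $\mathrm{Bun}_L$.

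**Proposition 3.5.1.** *We have $H_\lambda(\mathcal E^\eta)=\pi[h(\lambda)]$ if $\lambda$ lies over $\eta$, and $H_\lambda(\mathcal E^\eta)=0$ otherwise. For every representation $V$ of ${}^LG$, there is a $W_p$-equivariant isomorphism*
$$T_V\mathcal E^\eta\cong\bigoplus_\lambda\mathcal E^{\eta-\lambda}\boxtimes(V_\lambda\circ\phi_\chi)[h(\lambda)].$$

This is the sense in which $\bigoplus_\eta\mathcal E^\eta$ is an eigensheaf. We do not discuss higher coherences.

*Proof.* We first show that
$$i_0^*\mathrm{Act}_{-\gamma}i_{0!}\pi=0\quad\text{if $\gamma$ has nonzero image in }X_L.\tag{3.2}$$
We may assume that $\gamma$ maps to zero in $X_G$. Its image in $X_L$ then has a non-central slope. So some parabolic $P'$ with Levi factor $L$ lies in a maximal $Q$ with $\langle2\rho_Q,\gamma\rangle>0$. By irreducibility, $\pi=\mathrm{Ind}_{P'}\theta$. Hence
$$\mathrm{Act}_{-\gamma}i_{0!}\pi=\mathrm{Eis}_{P'}\mathrm{Act}_{-\gamma}i_{0!}\theta,$$
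and (HN1) gives (3.2).

The sets $U^L_\gamma$, for $L$-dominant $\gamma$ over $\eta$, exhaust the degree $\eta$ component. By Lemma 3.1.2, $\mathcal E^\eta$ is therefore a colimit of the sheaves $\mathrm{Act}_{-\gamma}i_{0!}\pi[h(\gamma)]$. Hence $i_0^*\mathcal E^\eta=0$ for $\eta\neq0$, while $i_0^*\mathcal E^0=\pi$ by (2.2). Since $\mathrm{Act}_\lambda\mathcal E^\eta=\mathcal E^{\eta-\lambda}[h(\lambda)]$, the first assertion follows.

The colimit presentation now gives $R\mathrm{Hom}(\mathcal E^\eta,\mathcal E^{\eta'})=0$ for $\eta\neq\eta'$. So the filtration of $T_V\mathcal E^\eta$ in Proposition 2.2.1 splits canonically. Lemma 3.1.1 computes its graded pieces. ∎

Let $X_L(\mu)\subset X_L$ be the image of the set of weights of $V_\mu$.

**Theorem 3.5.2.** *Let $A\in D_\chi(G)$ be ULA. Suppose that $H_\lambda(A)$ is a finite direct sum of shifts of $\pi$ for every weight $\lambda$ of $V_\mu$. Then*
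$$A|_{U_\mu}\cong\bigoplus_{\eta\in X_L(\mu)}\mathcal E^\eta|_{U_\mu}\otimes N_\eta$$
*for finite-dimensional graded vector spaces $N_\eta$. The sheaves $\mathcal E^\eta|_{U_\mu}$ have endomorphism ring $\Lambda$, and there are no nonzero maps between distinct ones.*

*Proof.* Call a ULA object $C\in D_\chi(G)$ *good* if $H_\lambda(C)$ is $\pi$-isotypic for all weights $\lambda$ of $V_\mu$.

*Step 1: truncation.* For $\eta\in X_L(\mu)$, let $U^\eta$ be the union of the $U_\lambda^L$, where $\lambda$ runs over the $L$-dominant weights of $V_\mu$ above $\eta$. Let $\widetilde{\mathcal E}^\eta$ be $\mathrm{Eis}_P$ of the extension by zero of $\mathcal L_\theta|_{U^\eta}$.

The intersection of two such sets $U^L_\lambda$ is another one, given by the minimum of the two weights in the dominance order. By Mayer–Vietoris and Lemma 3.1.2, $\widetilde{\mathcal E}^\eta$ is a finite colimit of sheaves $\mathrm{Act}_{-\lambda}i_{0!}\pi[h(\lambda)]$. By Lemma 2.3.2(2) it is supported on $U_\mu$.

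For every weight $\lambda$, the map $\widetilde{\mathcal E}^\eta\to\mathcal E^\eta$ becomes an isomorphism under $H_\lambda$. If $\lambda$ does not lie over $\eta$, both sides vanish by (3.2). If it does, use (2.2) and Lemma 2.3.2(2) for $L$. By Proposition 3.4.1, $\widetilde{\mathcal E}^\eta$ is the extension by zero of $\mathcal E^\eta|_{U_\mu}$.

*Step 2: maps to good objects.* Let $C$ be good, and let $\lambda$ be an $L$-dominant weight over $\eta$. We claim that $H_\lambda$ induces an isomorphism
$$R\mathrm{Hom}(\widetilde{\mathcal E}^\eta,C)\xrightarrow{\ \sim\ }R\mathrm{Hom}(\pi[h(\lambda)],H_\lambda C).\tag{3.3}$$
This map is restriction along $\mathrm{Act}_{-\lambda}i_{0!}\pi[h(\lambda)]\to\widetilde{\mathcal E}^\eta$. The cone of the latter is filtered by the points of $U^\eta\smallsetminus U_\lambda^L$, none of which is basic. By (2.1), its graded pieces have the form $\mathrm{Eis}_{P'}(i_{\eta'!}\rho)$, where $P'\subsetneq P$ and $P'\cap L\supset B_L$.

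By adjunction it suffices to show that $i_{\eta'}^*\mathrm{CT}^\chi_{\overline{P'}}C=0$. The character $\chi$ occurs in $\mathrm{Jac}_{B'}\pi$ only when $B'\cap L=B_L$. Hence $\mathrm{Jac}^\chi_{\overline{P'}}\pi=0$. By (2.4), $H_{\lambda'}$ kills $\mathrm{CT}^\chi_{\overline{P'}}C$ for every weight $\lambda'$ of $V_\mu$.

The point $i_{\eta'}$ induces a point of $U_\mu$. So Lemma 2.4.1 provides a constituent of $V_\mu$ over $\eta'$, for the dual of the Levi factor of $P'$. Proposition 3.4.1 for that Levi factor gives the required vanishing.

This proves (3.3). Taking $C=\mathcal E^{\eta'}$ gives the last sentence of the theorem.

*Step 3: propagation.* Let $C$ be good, let $\alpha\in\Delta_L$, and suppose that $\lambda$ and $\lambda+\alpha$ are weights. We claim that $H_\lambda C=0$ if and only if $H_{\lambda+\alpha}C=0$.

Let $M\subset L$ be the rank one Levi subgroup attached to $\alpha$. Let $P'\subset P$ contain $B_L$ and have Levi factor $M$. Then $\mathrm{Jac}_{P'}^\chi\pi$ is a character $\theta'$ of $M$. By (2.4) we may replace $(G,\pi,C)$ by $(M,\theta',C')$, where $C'=\mathrm{CT}^\chi_{P'}C$.

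Lemma 3.2.1 gives $\mathrm{Act}_\alpha i_{0!}\theta'=i_{0!}\sigma'$. Therefore
$$R\mathrm{Hom}(\theta',H_\lambda C')=R\mathrm{Hom}(\sigma',H_{\lambda+\alpha}C').$$
By Lemma 3.1.2, $R\mathrm{Hom}(\sigma',\theta')=R\mathrm{Hom}(\theta',\theta')[-2]$, which is nonzero. The claim follows by applying Lemma 2.1.3(1) to both sides.

*Step 4: conclusion.* Choose an $L$-dominant weight $\lambda_\eta$ over each $\eta\in X_L(\mu)$. Write $H_{\lambda_\eta}A=\pi[h(\lambda_\eta)]\otimes N_\eta$. By (3.3) there is a map
$$\bigoplus_\eta\widetilde{\mathcal E}^\eta\otimes N_\eta\to A$$
that is an isomorphism under every $H_{\lambda_\eta}$. Its cone is good. By Step 3 and Lemma 2.4.1, $H_\lambda$ kills the cone for all weights $\lambda$. By Proposition 3.4.1, the cone vanishes on $U_\mu$. ∎

## 4. Igusa varieties

We return to the setting of §1.1.

### 4.1. Initial steps

**4.1.1. The Igusa sheaf.** Fix a neat level $K^p$, and let $\mathbb H$ be the Hecke algebra of $\mathsf G(\mathbb A^{\infty,p})$ at this level. There is a ULA sheaf $\mathcal F$ on $U_\mu$ with an action of $\mathbb H$ and equivariant isomorphisms
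$$H^i(i_b^*\mathcal F)=(H^i_b)^{K^p},\qquad H^j(i_0^*T_V\mathcal F)=(H^{d+j}_{\rm Sh})^{K^p}(d/2).\tag{4.1}$$
We extend $\mathcal F$ by zero to $\mathrm{Bun}_G$.

In case (P), this is the main theorem of [CHZ] together with the remark on coefficients that follows it. In case (C), $\mathcal F$ is the pushforward of $\mathcal L_\xi$ from the Igusa stack, and (4.1) comes from proper base change [DHKZ, Thms. I, IV and §8.5]. To pass from torsion to rational coefficients, choose a lattice, take the derived limit and invert $\ell$. This preserves (4.1), since $i_b^*$ and $T_V$ commute with limits and colimits.

**4.1.2. The Lefschetz operator.** The complex $i_0^*T_VA$ is, up to shift and twist, the cohomology of the flag variety with coefficients pulled back from $A$. There is an equivariant line bundle on the flag variety whose pullback under the Hodge–Tate period map is the ample Hodge line bundle [Sc, CS]. Its Chern class defines a natural transformation $i_0^*T_V\to i_0^*T_V[2]$. On $\mathcal F$ this transformation satisfies hard Lefschetz, and by naturality it commutes with $\mathbb H$.

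**4.1.3. The multiplicities.** Let $\chi$ be regular, and suppose that $\pi_p$ has parameter $\phi_\chi$. By (4.1), $W^j(\pi)$ is a finite-dimensional module over the algebra $\widehat{\mathcal A}_V$ of §2.3. The simple modules of this algebra are the nonzero $V_\lambda$. We define $m^j_\lambda(\pi)$ to be the multiplicity of $V_\lambda$ in $W^j(\pi)$. It does not depend on $K^p$. The Weil group acts through $\mathcal A_V$, which gives (1.1).

**Lemma 4.1.4.** *For each weight $\lambda$ of $V$, there is an $\mathbb H$-equivariant isomorphism in the derived category of $G(\mathbb Q_p)$:*
$$H_\lambda(\mathcal F_\chi)\cong\bigoplus_{j,\pi}\big((\pi^p)^{K^p}\otimes\pi_p[-j]\big)^{\oplus m_\lambda^j(\pi)}.$$
*The sum runs over those $\pi$ for which $\pi_p$ has parameter $\phi_\chi$.*

*Proof.* A complex satisfying hard Lefschetz is the direct sum of its cohomology objects, functorially for maps that commute with the Lefschetz operator [De]. So $i_0^*T_V\mathcal F_\chi$ is, $\mathbb H$-equivariantly, a direct sum of objects $(\pi^p)^{K^p}\otimes\pi_p[-j]$.

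Each of these has endomorphism ring $\Lambda$, and only finitely many lie in a given Bernstein component. By Krull–Schmidt, the summand $H_\lambda(\mathcal F_\chi)$ has the same form. It is cut out by a primitive idempotent of $\widehat{\mathcal A}_V$ belonging to $V_\lambda$. The rank of this idempotent on $W^j(\pi)$ is $m_\lambda^j(\pi)$. ∎

### 4.2. Final steps

*Proof of Theorem 1.2.1.* The element $\lambda_b$ is $M$-minuscule, so by Lemma 2.4.1 it is a weight of $V$. Theorem 3.3.1 and Lemma 4.1.4 give an $\mathbb H$-equivariant isomorphism
$$\mathcal F_b[\theta]\cong\bigoplus_j\ \bigoplus_{\pi_p\ \rm relevant}\big((\pi^p)^{K^p}\otimes\mathrm{Red}(\pi_p)[-j-n(\pi_p)]\big)^{\oplus m^j_{\lambda_b}(\pi)}.\tag{4.2}$$
Take cohomology in degree $i-d_b$. By (4.1), this is the asserted isomorphism on $K^p$-invariants. These invariants are semisimple for all neat $K^p$, so $H^i_b[\theta]$ is semisimple, with the stated multiplicities. ∎

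*Proof of Corollary 1.2.2.* The first sentence is immediate. Since $n(\pi_p)\geq0$, the theorem also gives $i\geq d_b-a$.

For the upper bound, use the weight $\lambda^-$ of §3.2 in place of $\lambda$ in (3.1). This gives
$$R\mathrm{Hom}_{J_\eta}(\theta,\mathrm{Jac}_P\mathcal F_b)=R\mathrm{Hom}_M(\theta,\mathrm{Jac}_PH_{\lambda^-}\mathcal F_\chi)[r].$$
Let $z$ be the split rank of the center of $M$. If $\pi^p$ occurs in $H_b^i[\theta]$, then by (4.2) it occurs on the left in degree $i-d_b+z$, for a suitable $P$. Smooth representations of $M$ have cohomological dimension $r+z$. By Lemma 4.1.4, $\pi^p$ therefore occurs on the right only in degrees at most $a+z$. Thus $i\le d_b+a$.

For regular $\xi$ one can take $a=0$ [VZ]. ∎

*Proof of Theorem 1.2.3.* By Lemma 4.1.4 and the hypothesis on $\mathfrak m$, Theorem 3.5.2 applies to $\mathcal F_{\mathfrak m,\chi}$. So
$$\mathcal F_{\mathfrak m,\chi}\cong\bigoplus_\eta\mathcal E^\eta|_{U_\mu}\otimes N_\eta.$$

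Suppose that $\mathcal E^\eta[-k]$ occurs as a summand. By §4.1.2, the nonzero complex
$$i_0^*T_V\mathcal E^\eta[-k]=\bigoplus_{\lambda\mapsto\eta}\pi_\psi\otimes V_\lambda[h(\lambda)-k]$$
satisfies hard Lefschetz, so its degrees are symmetric about $0$. They are also symmetric about $k$, because $\bigoplus_{\lambda\mapsto\eta}V_\lambda$ is a representation of $\widehat L$. Hence $k=0$, and each $N_\eta$ sits in degree zero.

By Theorem 3.5.2, $\mathbb H$ acts through $\prod_\eta\mathrm{End}(N_\eta)$. For any weight $\lambda$ over $\eta$, Proposition 3.5.1 gives
$$H_\lambda(\mathcal F_{\mathfrak m,\chi})=\pi_\psi[h(\lambda)]\otimes N_\eta.$$
Compare this with Lemma 4.1.4. We find that $m^j_\lambda(\pi)=0$ for $j\neq-h(\lambda)$, and that
$$N_\eta\cong\bigoplus_\pi\big((\pi^p)^{K^p}\big)^{\oplus m_\lambda^{-h(\lambda)}(\pi)}.$$
In particular $m_\lambda^{-h(\lambda)}(\pi)$ depends only on $\eta$. It is the required integer $m_\eta(\pi)$. ∎
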